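\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cclaim}{Claim}

\def\HH{\mathcal{H}}
\def\I{\mathcal{I}}
\def\PP{\mathcal{P}}
\def\T{\mathcal{T}}
\def\N{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\Ex{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\ex{\mathrm{ex}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}

\title{The number of Sidon sets and of $C_4$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\{1,\ldots,n\}$ has $5^{(1/2+o(1))\sqrt n}$ Sidon subsets, and that there are $2^{(1/2+o(1))n^{3/2}}$ graphs on $n$ labelled vertices with no cycle of length four. The first result determines the exponent in a problem posed by Cameron and Erd\H{o}s in 1990. The second confirms, for $H = C_4$, the conjecture of Erd\H{o}s that there are $2^{(1+o(1))\ex(n,H)}$ graphs with no copy of $H$; we also prove this for every $K_{2,t}$ and for $K_{3,3}$. In addition, we find the typical size of each of these objects, and we count the Sidon sets of size $m$ up to a factor $e^{o(m)}$ whenever $n^{1/3}(\log n)^4 \le m = o(\sqrt n)$. The proofs use a reduction from uniform hypergraphs to graphs of bounded degree, and a sharp bound on the number of matchings in a graph in terms of its degrees.
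\end{abstract}

\maketitle

\section{Introduction}

How many sets avoid a given configuration, when even the largest such set is sparse? If the largest has $a$ elements, then its subsets provide $2^a$ examples. When $a$ is a positive proportion of the ground set, the total is usually $2^{(1+o(1))a}$, and the container method~\cite{BMS,ST} gives a general explanation for this. For sparse problems, such as those whose extremal examples come from finite geometry, the same methods typically give $2^{O(a)}$ and leave the constant undetermined. In this paper we shall find that constant in two classical cases.

The systematic study of such questions in the integers was begun by Cameron and Erd\H{o}s~\cite{CE}. Their conjecture that $[n] = \{1,\ldots,n\}$ has $O(2^{n/2})$ sum-free subsets was settled by Green~\cite{Green} and by Sapozhenko~\cite{Sap}, and was refined to sets of each given size by Alon, Balogh, Morris and Samotij~\cite{ABMS}. For recent progress on their question about progression-free sets, see Morris, Ortega and Ru\'e~\cite{MOR}. A third problem from~\cite{CE} asks for the number of \emph{Sidon sets}, that is, sets in which $a + b = c + d$ implies $\{a,b\} = \{c,d\}$.

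The largest Sidon set in $[n]$ has $(1+o(1))\sqrt n$ elements~\cite{ET,Singer}. Kohayakawa, Lee, R\"odl and Samotij~\cite{KLRS} showed that there are at most $2^{6.443\sqrt n}$ Sidon sets in $[n]$ when $n$ is large. Saxton and Thomason~\cite{ST,ST2} gave another proof of a bound of this form. They also observed that the trivial lower bound is not the truth, by constructing $5^{(1/2+o(1))\sqrt n} \ge 2^{1.16\sqrt n}$ Sidon sets. Our first theorem says that their construction is optimal.

\begin{thm}\label{thm:Sidon}
The set $[n]$ has $5^{(1/2+o(1))\sqrt n}$ Sidon subsets. Almost all of them have $(2/5+o(1))\sqrt n$ elements.
\end{thm}

We also prove a refinement in the spirit of~\cite{ABMS}. It is known from~\cite{KLRS} that, once $m$ is slightly larger than $n^{1/3}$, and as long as $m = o(\sqrt n)$, there are $(\Theta(n/m^2))^m$ Sidon sets of size $m$. Set
$$\rho \,=\, \max_{u > 0} \frac{\log(1+u)}{\sqrt u} \,=\, 0.8047\ldots \qquad \text{and} \qquad \kappa \,=\, \Big( \frac{e\rho}{2} \Big)^2 =\, 1.196\ldots,$$
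where, as throughout the paper, logarithms are natural.

\begin{thm}\label{thm:sparse}
If $n^{1/3}(\log n)^4 \le m = o(\sqrt n)$, then the number of Sidon subsets of $[n]$ of size $m$ is
$$\bigg( \big( \kappa + o(1) \big) \frac{n}{m^2} \bigg)^m.$$
\end{thm}

The exponent $1/3$ cannot be reduced, since for $m = o(n^{1/3})$ a greedy count gives $e^{-o(m)}\binom{n}{m}$ Sidon sets. We remark that Kwan and Pham~\cite{KP} and Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS} have recently obtained general variational formulae in the `critical regime', which here corresponds to $m = \Theta(n^{1/3})$. Our results concern larger sizes, at which the count is governed by algebraic constructions.

The corresponding problem for graphs is older. Let $\ex(n,H)$ be the largest number of edges in an $H$-free graph on $n$ vertices. Erd\H{o}s conjectured (see~\cite{BS,KW,MS}) that if $H$ contains a cycle, then there are $2^{(1+o(1))\ex(n,H)}$ $H$-free graphs with vertex set $[n]$. Erd\H{o}s, Frankl and R\"odl~\cite{EFR} proved this for non-bipartite $H$. The first bipartite case is the four-cycle, for which $\ex(n,C_4) = (1/2+o(1))n^{3/2}$, see~\cite{Brown,ERS}. In 1982, Kleitman and Winston~\cite{KW} proved an upper bound of $2^{1.082n^{3/2}}$ by introducing what is now called the graph container method; their constant was later improved very slightly by Balogh and Wagner~\cite{BW}. Bounds with an unspecified or non-optimal constant in the exponent were obtained for complete bipartite graphs by Balogh and Samotij~\cite{BS}, for even cycles by Morris and Saxton~\cite{MS}, and much more generally by Ferber, McKinley and Samotij~\cite{FMS}. Morris and Saxton also showed that the conjecture is false for $C_6$. To our knowledge, it has not previously been verified for any connected bipartite graph that contains a cycle.

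\begin{thm}\label{thm:C4}
Let $H$ be $C_4$, or $K_{2,t}$ for some $t \ge 3$, or $K_{3,3}$. Then there are
$$2^{(1+o(1))\ex(n,H)}$$
$H$-free graphs on $[n]$, and almost all of them have $(1/2+o(1))\ex(n,H)$ edges.
\end{thm}

For $K_{2,t}$, the typical number of edges was known~\cite{BS} to lie between $\ex(n,H)/12$ and $(1-c)\ex(n,H)$, for some small $c > 0$. The counting statement in Theorem~\ref{thm:C4} is a special case of the following result, in which the exponent is exactly F\"uredi's asymptotic upper bound~\cite{Fur2} for $\ex(n,K_{s,t})$.

\begin{thm}\label{thm:Kst}
For every fixed $2 \le s \le t$, the number of $K_{s,t}$-free graphs on $[n]$ is at most
$$2^{\left( \frac12 (t-s+1)^{1/s} + o(1) \right) n^{2-1/s}}.$$
\end{thm}

The proofs have two main ingredients. The first (Lemma~\ref{lem:pairs}) applies to every uniform hypergraph, with no assumption on its degrees. It says that, at a small cost in the number of independent sets, we may pass to a set of vertices in which every edge contains an edge of a fixed graph of bounded degree. In our applications, this forces the set to resemble a blow-up of an object that avoids the forbidden configuration. The classical extremal arguments then bound the sum of the \emph{square roots} of the sizes of the classes of this blow-up. A Sidon set uses at most one element from almost every class, and Theorem~\ref{thm:Sidon} reflects the fact that the integer $j = 4$ maximizes $(1+j)^{1/\sqrt j}$.

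In a graph each edge lies in two classes, one at each end, so we are led to count matchings. For a graph $F$, let $M_F(\lambda)$ be the sum of $\lambda^{|I|}$ over all matchings $I$ in $F$, including the empty one. Our second ingredient is the following inequality.

\begin{thm}\label{thm:match}
There exists $0 < \eps_0 < 1/2$ such that, if $|\lambda - 1| \le \eps_0$, then every graph $F$ satisfies
$$M_F(\lambda) \,\le\, \prod_{v \in V(F)} (1+\lambda)^{\sqrt{\deg(v)}/2}.$$
\end{thm}

Equality holds when $F$ is a single edge. There is very little room elsewhere: for $F = C_4$ and $\lambda = 1$ the inequality reads $7 \le 7.10\ldots$, and for $\lambda = 0.9$ it is false. Since the proof singles out the trivial blow-up, we expect the following structural statement, which our methods do not give.

\begin{conj}
From almost every $C_4$-free graph on $[n]$ one can delete $o(n^{3/2})$ edges to obtain a subgraph of a $C_4$-free graph on $[n]$ with $(1/2+o(1))n^{3/2}$ edges.
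\end{conj}

The paper is arranged as follows. Section~\ref{sec:prelim} contains the two container lemmas that we need. In Section~\ref{sec:lower} we give the lower bounds for Sidon sets, and in Section~\ref{sec:occ} we count the Sidon subsets of an approximate blow-up. Theorem~\ref{thm:match} is proved in Section~\ref{sec:match}, Theorems~\ref{thm:Sidon} and~\ref{thm:sparse} in Section~\ref{sec:Sidon}, and Theorems~\ref{thm:C4} and~\ref{thm:Kst} in Section~\ref{sec:graphs}.

\section{Preliminaries}\label{sec:prelim}

Let $\I$ be a non-empty family of subsets of a finite set $V$ which is \emph{decreasing}, that is, closed under taking subsets. Given $\lambda > 0$, we call $\lambda^{|I|}$ the \emph{weight} of a set $I$, and for $X \subset V$ we write
$$Z_X(\lambda) \,=\, \sum_{I \in \I,\; I \subset X} \lambda^{|I|} \qquad \text{and} \qquad Z(\lambda) = Z_V(\lambda).$$
We shall work in two settings, in each of which $\log Z(\lambda)$ will be measured against a parameter~$\mu$.
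\begin{itemize}
\item[(S)] $V = [n]$ and $\I$ is the family of Sidon sets. Here $n^{-1/3}(\log n)^7 \le \lambda \le 2$, and we set $q = \lceil 1/\lambda \rceil$ and $\mu = \sqrt{n/q}$. Note that $1 \le \lambda q \le 2$ and $q = o(\mu)$.
\item[(G)] $V = E(K_n)$ and $\I$ is the family of $K_{s,t}$-free graphs, where $2 \le s \le t$ are fixed and graphs are identified with their edge sets. Here $1/2 \le \lambda \le 2$, and we set $q = 1$ and $\mu = n^{2-1/s}$.
\end{itemize}
In both settings $n$ is assumed to be sufficiently large, and no constant depends on $\lambda$.

\subsection{Two simple estimates}

For every set $W$, every $a \ge 0$ and every $0 < \tau \le 1$, we have
\begin{equation}\label{eq:small}
\sum_{T \subset W,\; |T| \le a} \lambda^{|T|} \,\le\, \tau^{-a} (1+\tau\lambda)^{|W|} \,\le\, \exp\big( a\log(1/\tau) + \tau\lambda|W| \big).
\end{equation}
Typical sizes will be found using the following standard observation.

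\begin{lemma}\label{lem:typical}
Consider a sequence of families, and a sequence $\nu \to \infty$, such that $\nu^{-1}\log Z(\lambda) \to \psi(\lambda)$ for every $\lambda$ in a neighbourhood of $1$. If $\psi$ is differentiable at $1$, then almost all members of $\I$ have size $(\psi'(1) + o(1))\nu$.
\end{lemma}

\begin{proof}
For $\lambda > 1$, the proportion of members of size at least $a\nu$ is at most $\lambda^{-a\nu}Z(\lambda)/Z(1)$. If $a > \psi'(1)$ and $\lambda$ is close enough to $1$, then this tends to zero. The same argument with $\lambda < 1$ deals with the lower tail.
\end{proof}

\subsection{Containers of the right order of magnitude}

We begin from the following known bounds, which we state with unspecified constants.

\begin{thm}\label{thm:known}
For every $2 \le s \le t$ there exist $C,\alpha > 0$ such that the following hold for all large $n$.
\begin{itemize}
\item[$(a)$] \textup{(Kohayakawa, Lee, R\"odl and Samotij~\cite{KLRS})} If $m \ge n^{1/3}(\log n)^2$, then $[n]$ has at most $(Cn/m^2)^m$ Sidon subsets of size $m$.
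\item[$(b)$] \textup{(Balogh and Samotij~\cite{BS})} If $m \ge n^{2-1/s-\alpha}$, then there are at most $(Cn^{2s-1}/m^s)^m$ $K_{s,t}$-free graphs on $[n]$ with $m$ edges.
\end{itemize}
\end{thm}

The next lemma converts these bounds into a container. The idea of defining containers by conditional probabilities appears in the work of Campos and Samotij~\cite{CS} and of Nenadov and Pham~\cite{NP}.

\begin{lemma}\label{lem:first}
In each of the settings \textup{(S)} and \textup{(G)}, for every $\eps > 0$ there is a constant $K$ such that some $X \subset V$ satisfies $|X| \le Kq\mu$ and $Z(\lambda) \le e^{\eps\mu} Z_X(\lambda)$.
\end{lemma}

\begin{proof}
The sets that are too small for Theorem~\ref{thm:known} contribute at most $e^{o(\mu)}$ to $Z(e\lambda)$. Those of each larger size $m$ contribute at most $(C'\mu/m)^{sm}$, where $C'$ is a constant and we take $s = 2$ in setting (S). Consequently $Z(e\lambda) \le e^{L\mu}$ for some constant $L$, and there exists $\delta > 0$ such that the members of $\I$ of size at most $\delta\mu$ have total weight at most $e^{\eps\mu}$.

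Set $\theta = e^{-L/\delta}$, and for $T \subset V$ define
$$f(T) = \sum_{T \subset I \in \I} \lambda^{|I \setminus T|} \qquad \text{and} \qquad X(T) = \big\{ x \notin T : f(T \cup \{x\}) \ge \theta f(T) \big\}.$$
Let $T \in \I$, so that $f(T) \ge 1$, and choose a random $I \in \I$ containing $T$ with probability $\lambda^{|I \setminus T|}/f(T)$. Each element of $X(T)$ lies in $I$ with probability at least $\theta\lambda$. Since $I \setminus T \in \I$, Jensen's inequality gives
$$\theta\lambda|X(T)| \,\le\, \Ex|I \setminus T| \,\le\, \log \Ex\, e^{|I \setminus T|} \,\le\, \log Z(e\lambda) \,\le\, L\mu.$$
Thus $|X(T)| \le Kq\mu$, where $K = 2L/\theta$.

Now, given any $I \in \I$, start with $T = \emptyset$ and add to $T$ an element of $I \setminus (T \cup X(T))$ for as long as one exists. Throughout this process we have $1 \le f(T) \le \theta^{|T|}e^{L\mu}$, so it ends with $|T| \le \delta\mu$ and $I \setminus T \subset X(T)$. Hence $Z(\lambda) \le \sum_T \lambda^{|T|}Z_{X(T)}(\lambda)$, where the sum is over $T \in \I$ of size at most $\delta\mu$. Let $X$ be the set $X(T)$ for which $Z_{X(T)}(\lambda)$ is largest.
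\end{proof}

\subsection{A structural lemma for uniform hypergraphs}

For a hypergraph $\HH$, let $\Delta_\ell(\HH)$ be the largest number of edges that contain a given set of $\ell$ vertices. We shall use the container lemma of Balogh, Morris and Samotij.

\begin{thm}[Proposition~3.1 of~\cite{BMS}]\label{thm:BMS}
For every $k \in \N$ and $c > 0$ there exists $\delta > 0$ with the following property. Let $p \in (0,1)$, and let $\HH$ be a non-empty $k$-uniform hypergraph on a set $W$ such that
$$\Delta_\ell(\HH) \,\le\, c\, p^{\ell-1} e(\HH)/|W| \qquad \text{for every } \ell \in [k].$$
Then there is a function $f$ such that every independent set $I$ has a subset $T$ with
$$|T| \le kp|W|, \qquad I \setminus T \subset f(T) \subset W \qquad \text{and} \qquad |f(T)| \le (1-\delta)|W|.$$
\end{thm}

The hypothesis of this theorem can fail in a container that is larger than the extremal examples by a constant factor, and blow-ups show that it really does fail. The following lemma describes the sets in which no further progress is possible. The device of choosing a subhypergraph greedily, subject to bounds on its degrees, is familiar from~\cite{MS}.

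\begin{lemma}\label{lem:pairs}
For every $k \ge 2$ and $\eps > 0$ there exists $B$ with the following property. Let $\HH$ be a $k$-uniform hypergraph on $V$, and let $\I$ be a decreasing family of independent sets of $\HH$. Let $q \in \N$ and $0 < \lambda \le 2/q$, and suppose that either $q = 1$, or $k = 4$ and $\Delta_3(\HH) \le 3$. Then there exist $X \subset V$ and a graph $\Gamma$ on $X$, of maximum degree at most $Bq$, such that:
\begin{itemize}
\item[$(a)$] $Z_V(\lambda) \le e^{\eps|V|/q} Z_X(\lambda)$;
\item[$(b)$] all but at most $Bq^3|V|$ edges of $\HH[X]$ contain an edge of $\Gamma$, and if $q = 1$ then all of them do.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta$ be given by Theorem~\ref{thm:BMS} with $c = 12k/\eps$. Choose $\tau \in (0,1)$ with $k\tau\log(1/\tau) + 2\tau < \eps\delta/2$, and then a large integer $L \ge \tau^{-k}$.

Let $W \subset V$ maximize $Z_W(\lambda) e^{-\eps|W|/2q}$. Let $\HH'$ be a maximal subhypergraph of $\HH[W]$ such that
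$$\Delta_1(\HH') \le Lq^3 \qquad \text{and} \qquad \Delta_2(\HH') \le q^2,$$
and let $Y$ be the set of vertices of degree exactly $Lq^3$ in $\HH'$.

Suppose that $|Y| > \eps|W|/4$. Then $c \cdot e(\HH')/|W| \ge 3Lq^3$. Setting $p = \tau/q$, we obtain
$$c\,p^{\ell-1} e(\HH')/|W| \,\ge\, 3L\tau^{\ell-1}q^{4-\ell} \,\ge\, \Delta_\ell(\HH')$$
for every $\ell \in [k]$, under either of our hypotheses. So Theorem~\ref{thm:BMS} applies to $\HH'$. By the choice of $W$, each of the resulting containers satisfies $Z_{f(T)}(\lambda) \le e^{-\eps\delta|W|/2q}Z_W(\lambda)$. Thus, by~\eqref{eq:small} and the choice of $\tau$,
$$Z_W(\lambda) \,\le\, e^{-\eps\delta|W|/2q} Z_W(\lambda) \sum_{T \subset W,\; |T| \le kp|W|} \lambda^{|T|} \,<\, Z_W(\lambda),$$
which is a contradiction.

Hence $|Y| \le \eps|W|/4$. The set $X = W \setminus Y$ satisfies $(a)$, since
$$Z_V(\lambda) \le e^{\eps|V|/2q}Z_W(\lambda) \qquad \text{and} \qquad Z_W(\lambda) \le (1+\lambda)^{|Y|}Z_X(\lambda).$$
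Let $\Gamma$ consist of the pairs in $X$ that lie in exactly $q^2$ edges of $\HH'$; its maximum degree is at most $kLq$. By maximality, an edge of $\HH[X]$ that contains no edge of $\Gamma$ belongs to $\HH'$, and $e(\HH') \le Lq^3|V|$. Finally, if $q = 1$ then every pair inside an edge of $\HH'[X]$ is an edge of $\Gamma$. This proves $(b)$ with $B = kL$.
\end{proof}

\section{A lower bound on the number of Sidon sets}\label{sec:lower}

In this section we record what is given by the blow-up construction of~\cite{KLRS,ST2}. Define
$$\varphi(\lambda) \,=\, \max_{j \in \N} \frac{\log(1+\lambda j)}{\sqrt j}.$$
In setting (S), the choice $j = q$ and the definition of $\rho$ show that
\begin{equation}\label{eq:phi}
\frac{\log 2}{\sqrt q} \,\le\, \varphi(\lambda) \,\le\, \rho\sqrt\lambda.
\end{equation}
In particular $\varphi(\lambda)\sqrt n = \Theta(\mu)$, and the maximum is attained at some $j = O(q)$.

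\begin{prop}\label{prop:lower}
In setting \textup{(S)} we have $\log Z(\lambda) \ge (1+o(1))\varphi(\lambda)\sqrt n$. Moreover, if $m \to \infty$ and $m = o(\sqrt n)$, then $[n]$ has at least $((\kappa+o(1))n/m^2)^m$ Sidon subsets of size $m$.
\end{prop}

\begin{proof}
For each prime $p$, Singer~\cite{Singer} constructed a Sidon set $Y$ of size $p+1$ in the integers modulo $p^2+p+1$. Any set of integers whose elements have distinct residues, all lying in $Y$, is a Sidon set. Let $j$ attain the maximum in $\varphi(\lambda)$, and let $p$ be the largest prime with $p^2+p+1 \le n/j$. Then $Z(\lambda) \ge (1+\lambda j)^{p+1}$, and $p \sim \sqrt{n/j}$ by the Prime Number Theorem. This proves the first statement.

For the second, let $u$ attain the maximum in the definition of $\rho$, and set $\theta = u/(1+u)$. Differentiating, we find that $\log(1+u) = 2\theta$, and so $\rho^2 = 4\theta^2/u$. Choose a prime $p \sim m/\theta$. Each residue class contains $(1+o(1))\theta^2n/m^2$ elements of $[n]$, and by Stirling's formula
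$$\binom{p+1}{m} \,=\, e^{o(m)}(1+u)^p u^{-m} \,=\, \bigg( \frac{e^2+o(1)}{u} \bigg)^m.$$
Since $e^2\theta^2/u = \kappa$, the result follows.
\end{proof}

\section{Occupancy argument}\label{sec:occ}

In the construction above, two elements of the same class differ by one of a few fixed numbers. There is a second possibility, which is that their sum is one of a few fixed numbers. In this section we count the Sidon subsets of a set that carries relations of both kinds.

Let $X,P,Q \subset \ZZ$ be finite sets with $0 \in P = -P$, and set $g = |P| + |Q|$. For $x \in X$, define
\begin{equation}\label{eq:D}
D(x) \,=\, \big| \big\{ y \in X : x - y \in P \text{ or } x + y \in Q \big\} \big|.
\end{equation}
This relation need not be transitive. Nevertheless, the next proposition gives essentially the bound that we would obtain if $X$ were divided into classes, with $x$ in a class of size $D(x)$, and at most one element were chosen from each.

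\begin{prop}\label{prop:occ}
Let $\I$ be the family of Sidon sets. For all $\lambda > 0$ and $R \in \N$,
$$\log Z_X(\lambda) \,\le\, \sum_{x \in X} \frac{\log(1+\lambda D(x))}{D(x)} \,+\, (1 + \lambda g) \bigg( \frac{\lambda|X|}{R} + 2R\,4^R g \bigg).$$
\end{prop}

As in the occupancy method of Davies, Jenssen, Perkins and Roberts~\cite{DJPR}, we shall bound the expected size of a random set and then integrate. To make up for the lack of transitivity, we first average the marginals along a random walk.

\begin{proof}
Let $A$ be the symmetric $0/1$ matrix, indexed by $X$, of the relation in~\eqref{eq:D}. Its row sums are the numbers $D(x) \le g$, so the eigenvalues of the Laplacian $L = \mathrm{diag}(D) - A$ lie in $[0,2g]$. The matrix $U = (\mathrm{Id} - L/2g)^R$ is symmetric and doubly stochastic, and
\begin{equation}\label{eq:LU}
\|LU\| \,\le\, \max_{0 \le y \le 1} 2gy(1-y)^R \,\le\, 2g/R.
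\end{equation}

Say that a non-negative matrix has \emph{mass} at most $a$ if it is bounded entrywise by $\sum_\sigma a_\sigma \mathbf{1}[\sigma(x) = y]$, where $\sigma$ ranges over the translations and reflections of $\ZZ$, and the coefficients $a_\sigma \ge 0$ have sum at most $a$. Mass is submultiplicative. The matrices $A$ and $\mathrm{Id} - L/2g$ have mass at most $g$ and $2$, respectively. If $S$ is a Sidon set, then for each $\sigma$ there are at most two ordered pairs $(y,y')$ of distinct elements of $S$ with $\sigma(y) = y'$. Hence, for every Sidon set $S \subset X$ and every $z > 0$,
\begin{equation}\label{eq:mass}
\sum_{y \ne y' \in S} \big( UAU + zUA^2U \big)(y,y') \,\le\, 2 \cdot 4^R g(1+zg).
\end{equation}

Now let $S$ be a random Sidon subset of $X$, chosen with probability proportional to $z^{|S|}$. Since $\I$ is decreasing, every non-negative function $F$ and every $y \in X$ satisfy
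\begin{equation}\label{eq:remove}
\Ex\big[ \mathbf{1}[y \in S]\, F(S \setminus \{y\}) \big] \,\le\, z\,\Ex F(S).
\end{equation}
In particular, $p(y) := \Pr(y \in S) \le z$. Set $\bar p = Up$. For $x \in X$, define $h_x(y) = (AU)(x,y)$, and note that $0 \le h_x \le 1$, since the columns of $U$ sum to $1$. The function $F(T) = \prod_{y \in T}(1 - h_x(y))$ satisfies
$$1 - \sum_{y \in T} h_x(y) \,\le\, F(T) \,\le\, 1 - \sum_{y \in T} h_x(y) + \sum_{y \ne y' \in T} h_x(y)h_x(y').$$
Apply~\eqref{eq:remove} to this function, multiply by $U(x,y)$, and sum over $y$. We obtain
$$\bar p(x) \,\le\, z\big( 1 - (A\bar p)(x) \big) + \xi(x), \quad \text{where} \quad \xi(x) = \Ex \sum_{y \ne y' \in S} \big( U(x,y) + zh_x(y) \big) h_x(y').$$
Since $A = \mathrm{diag}(D) - L$, it follows that
$$\big( 1 + zD(x) \big)\bar p(x) \,\le\, z + z|(L\bar p)(x)| + \xi(x).$$
By~\eqref{eq:LU} and the Cauchy--Schwarz inequality we have $\sum_x |(L\bar p)(x)| \le 2gz|X|/R$. Moreover, $\sum_x \xi(x)$ is the expectation of the left-hand side of~\eqref{eq:mass}, and $\sum_x \bar p(x) = \Ex|S|$. Therefore
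$$z\frac{d}{dz}\log Z_X(z) \,=\, \Ex|S| \,\le\, \sum_{x \in X} \frac{z}{1+zD(x)} + \frac{2gz^2|X|}{R} + 2 \cdot 4^R g(1+zg).$$
To finish, divide by $z$, integrate from $\lambda/R$ to $\lambda$, and use the bounds $\log Z_X(\lambda/R) \le \lambda|X|/R$ and $\log R \le R$.
\end{proof}

\section{Matchings and degrees}\label{sec:match}

In this section we prove Theorem~\ref{thm:match}. Write
$$\beta = \sqrt{1+\lambda}, \qquad \Phi(F) = \sum_{v \in V(F)} \sqrt{\deg(v)} \qquad \text{and} \qquad a_k = \sqrt k - \sqrt{k-1},$$
so that our aim is to show that $M_F(\lambda) \le \beta^{\Phi(F)}$. The sequence $a_k$ is decreasing, so each time an edge is removed at a vertex of degree at most $k$, the contribution of that vertex to $\Phi$ falls by at least $a_k$. The proof will use finitely many numerical inequalities. We shall check that each is strict at $\lambda = 1$, and hence valid in a neighbourhood of $1$.

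\begin{proof}[Proof of Theorem~\ref{thm:match}]
We use induction on the number of edges. Both sides are multiplicative over components, and are equal for an isolated vertex and for a single edge. We may therefore assume that $F$ is connected and has maximum degree $\Delta \ge 2$.

For every edge $uv$ we have $M_F = M_{F - uv} + \lambda M_{F-u-v}$. It therefore suffices to find an edge $uv$, and numbers $x \le \Phi(F) - \Phi(F - uv)$ and $y \le \Phi(F) - \Phi(F-u-v)$, such that
\begin{equation}\label{eq:xy}
\beta^{-x} + \lambda\beta^{-y} \,\le\, 1.
\end{equation}

\medskip
\noindent\textbf{Case 1:} $\Delta = 2$.
\medskip

If $F$ is a path, then a pendant edge gives $x = \sqrt2$ and $y = 2\sqrt2$, and at $\lambda = 1$ the left-hand side of~\eqref{eq:xy} is less than $0.99$. If $F$ is a cycle of length $\ell$, then the usual recurrence gives $M_F = r_+^\ell + r_-^\ell$, where $r_\pm = (1 \pm \sqrt{1+4\lambda})/2$. Using the monotonicity of $\ell_p$-norms when $\ell \ge 4$, and the fact that $r_- < 0$ when $\ell = 3$, we get
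$$M_F^{4/\ell} \,\le\, r_+^4 + r_-^4 \,=\, 1 + 4\lambda + 2\lambda^2 \,\le\, \beta^{4\sqrt2},$$
as required. At $\lambda = 1$ the last inequality is $7 < 2^{2\sqrt2}$.

\medskip
From now on $\Delta \ge 3$. Among all edges $uv$ with $\deg(v) = \Delta$, choose one for which $k = \deg(u)$ is largest. All neighbours of $v$ have degree at most $k$, so we may take
\begin{equation}\label{eq:xydef}
x = a_\Delta + a_k \qquad \text{and} \qquad y = \sigma + (\Delta-1)a_k + (k-1)a_\Delta, \qquad \text{where } \sigma = \sqrt\Delta + \sqrt k.
\end{equation}

\medskip
\noindent\textbf{Case 2:} $\sigma \ge 4$.
\medskip

Let $x_0 = 1/(2\sqrt\Delta) + 1/(2\sqrt k)$, so $2/\sigma \le x_0 \le 1$. Since $a_j \ge 1/(2\sqrt j)$ and $\Delta/\sqrt k + k/\sqrt\Delta \ge \sigma$, we have $x \ge x_0$ and $y \ge 3\sigma/2 - x_0$. Thus~\eqref{eq:xy} holds if $\lambda \le \beta^{3\sigma/2}\zeta(1-\zeta)$, where $\zeta = \beta^{-x_0}$. As $1/2 \le \zeta \le \beta^{-2/\sigma}$, it is enough that
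$$\lambda \,\le\, \frac{\beta^{3\sigma/2}}{\sigma} \cdot \beta^{-2/\sigma} \cdot \sigma\big( 1 - \beta^{-2/\sigma} \big).$$
Since $\log\beta > 1/6$, each of the three factors is increasing for $\sigma \ge 4$. At $\sigma = 4$ and $\lambda = 1$ their product is $8 \cdot 2^{-1/4}(1 - 2^{-1/4}) > 1.07$.

\medskip
\noindent\textbf{Case 3:} $\sigma < 4$ and $(k,\Delta) \ne (2,3)$.
\medskip

The possibilities are listed below, with the bounds given by~\eqref{eq:xydef}.
$$\begin{array}{c|c|c|c|c}
k & \Delta & x \ge & y \ge & 2^{-x/2} + 2^{-y/2} < \\ \hline
1 & 3,\ldots,8 & 1 & 4.7 & 0.904 \\
2 & 4,5,6 & 0.627 & 4.92 & 0.987 \\
3 & 3 & 0.635 & 4.735 & 0.997 \\
3 & 4,5 & 0.553 & 5.22 & 0.990
\end{array}$$

\medskip
\noindent\textbf{Case 4:} $k = 2$ and $\Delta = 3$.
\medskip

By the choice of $uv$, no two vertices of degree $3$ are adjacent. Let $v'$ be the other neighbour of $u$. If $\deg(v') \le 2$, then we may improve $y$ to $\sigma + 3a_2 > 4.388$. Since $x > 0.732$, this gives $2^{-x/2} + 2^{-y/2} < 0.995$. If $\deg(v') = 3$, then we use instead the identity
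$$M_F \,=\, M_{F-u} + \lambda M_{F-u-v} + \lambda M_{F-u-v'}.$$
Deleting $u$ reduces $\Phi$ by $\sqrt2 + 2a_3 > 2.04$, and each of the other two deletions reduces it by at least $\sigma + 2a_2 + a_3 > 4.29$. As $2^{-1.02} + 2 \cdot 2^{-2.145} < 0.95$, the induction step follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:Sidon} and~\ref{thm:sparse}}\label{sec:Sidon}

Both theorems will be deduced from the following weighted statement.

\begin{thm}\label{thm:weightedS}
In setting \textup{(S)} we have $\log Z(\lambda) = (1+o(1))\varphi(\lambda)\sqrt n$.
\end{thm}

Here is an outline of the proof. The lemmas of Section~\ref{sec:prelim} give a set $X$ in which nearly every additive quadruple contains an edge of a sparse graph. In Claim~\ref{cl:popular} we deduce that nearly every quadruple involves one of a few popular sums or differences. These define the function $D$ of Section~\ref{sec:occ}, and Claim~\ref{cl:pairs} shows that $D^{-1/2}$ behaves like the indicator function of a Sidon set. In Claim~\ref{cl:ET} we bound its sum by the argument of Erd\H{o}s and Tur\'an~\cite{ET}, and Proposition~\ref{prop:occ} then completes the proof.

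\begin{proof}[Proof of Theorem~\ref{thm:weightedS}]
The lower bound is given by Proposition~\ref{prop:lower}. For the upper bound, fix a sufficiently small $\eps > 0$, and set $N = q\mu = \sqrt{qn}$. Note that $q^2 = o(N)$.

Let $\HH$ be the hypergraph of $4$-element sets $\{a,b,c,d\} \subset [n]$ with $a + b = c + d$, so that $\Delta_3(\HH) \le 3$. Apply Lemma~\ref{lem:first}, and then apply Lemma~\ref{lem:pairs} inside the resulting set, with $\eps/K$ in place of $\eps$. We obtain constants $K$ and $B$, a set $X \subset [n]$ with
\begin{equation}\label{eq:X}
|X| \le KN \qquad \text{and} \qquad Z(\lambda) \le e^{2\eps\mu}Z_X(\lambda),
\end{equation}
and a graph $\Gamma$ on $X$ of maximum degree at most $Bq$, such that all but $O(q^3N) = o(qN^2)$ edges of $\HH[X]$ contain an edge of $\Gamma$. Implicit constants may depend on $\eps$ from now on.

Let $r(h)$ and $r^+(h)$ denote the numbers of pairs $(a,b) \in X^2$ with $a - b = h$ and with $a + b = h$, respectively. Set $C = 6(B+1)K$ and $\gamma = \eps^4/2C$, and define
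$$P = \{0\} \cup \big\{ h : r(h) \ge \gamma N \big\} \qquad \text{and} \qquad Q = \big\{ h : r^+(h) \ge \gamma N \big\}.$$
By a \emph{quadruple} we mean an element $(a,b,a',b')$ of $X^4$ with $a - b = a' - b'$. Call it \emph{exceptional} if $a - b \notin P$, $a - a' \notin P$ and $a + b' \notin Q$.

\begin{cclaim}\label{cl:popular}
We have $|P| + |Q| = O(q)$, and at most $(\eps^4/2 + o(1))qN^2$ quadruples are exceptional.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:popular}]
In all but $o(qN^2)$ quadruples, some two entries are equal or adjacent in $\Gamma$. There are at most $6(Bq+1)|X| \le CqN$ ways to choose the positions and values of these two entries. The number of ways to complete them to a quadruple is then $r(a-b)$, $r(a-a')$ or $r^+(a+b')$, according to the positions chosen.

This number is always at most $|X|$, so there are $O(qN^2)$ quadruples. Since the number of quadruples equals both $\sum_h r(h)^2$ and $\sum_h r^+(h)^2$, the first statement follows. If one of the completions is exceptional, then there are fewer than $\gamma N$ completions, and this gives the second statement.
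\end{proof}

Define $D$ by~\eqref{eq:D}, and call $(a,b) \in X^2$ \emph{good} if $r(a-b) \le \min\{D(a),D(b)\} + \eps q$.

\begin{cclaim}\label{cl:pairs}
All but at most $\eps^3N^2$ pairs in $X^2$ are good.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:pairs}]
Only $O(qN) = o(N^2)$ pairs have $a - b \in P$, so suppose that $a - b \notin P$. Let $E(a,b)$ be the number of exceptional quadruples that begin with $(a,b)$. Let $\nu(a)$ be the number of $x \in X$ such that both $a - x \in P$ and $a + x \in Q$. Since $a-x$ and $a+x$ determine $a$ and $x$, we have $\sum_a \nu(a) \le |P||Q| = O(q^2)$.

A quadruple $(a,b,a',b')$ that is not exceptional has $a - a' \in P$ or $a + b' \in Q$, and it is determined by either one of $a'$ and $b'$. There are therefore at most $D(a) + \nu(a)$ of them. Since $a - a' = b - b'$ and $a + b' = b + a'$, there are also at most $D(b) + \nu(b)$. Hence, if $(a,b)$ is not good, then
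$$E(a,b) + \nu(a) + \nu(b) \,>\, \eps q.$$
By Claim~\ref{cl:popular}, the sum of the left-hand side over all pairs is at most $(\eps^4/2 + o(1))qN^2$, and the claim follows.
\end{proof}

For $a \in X$, set $w(a) = (D(a) + \eps q)^{-1/2}$.

\begin{cclaim}\label{cl:ET}
$\sum_{a \in X} w(a) \le (1+\eps)\sqrt n$.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:ET}]
A good pair satisfies $w(a)w(b) \le 1/r(a-b)$, so the sum of $w(a)w(b)$ over the good pairs with any given difference is at most $1$. By Claim~\ref{cl:pairs}, the sum over all pairs that are not good is at most $\eps^3N^2/(\eps q) = \eps^2n$.

Let $\ell = \lceil \eps n \rceil$. There are $n + \ell - 1 \le (1+\eps)n$ intervals of $\ell$ consecutive integers that meet $[n]$, and $a$ and $b$ lie together in $(\ell - |a-b|)_+$ of them. Applying the Cauchy--Schwarz inequality to the sums of $w$ over these intervals, we get
$$\bigg( \ell\sum_{a \in X} w(a) \bigg)^2 \le\, (1+\eps)n \sum_{a,b \in X} w(a)w(b)\big( \ell - |a-b| \big)_+ \,\le\, (1+\eps)n\big( \ell^2 + \eps^2n\ell \big).$$
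This is at most $(1+\eps)^2n\ell^2$, as required.
\end{proof}

We now apply Proposition~\ref{prop:occ}. By Claim~\ref{cl:popular} we have $\lambda g = O(1)$ and $g = o(\mu)$, and by~\eqref{eq:X} we have $\lambda|X| \le 2K\mu$. Thus, if $R$ is a sufficiently large constant, then
\begin{equation}\label{eq:ZX}
\log Z_X(\lambda) \,\le\, \sum_{a \in X} \frac{\log(1+\lambda D(a))}{D(a)} + \eps\mu.
\end{equation}
We claim that each summand is at most $(1+\sqrt\eps)\varphi(\lambda)w(a)$. Indeed, it is at most $\varphi(\lambda)D(a)^{-1/2}$, which suffices if $D(a) \ge \sqrt\eps\, q$. It is also at most $\lambda \le 2/q$, and if $D(a) < \sqrt\eps\, q$ then, by~\eqref{eq:phi},
$$\varphi(\lambda)w(a) \,\ge\, \frac{\log 2}{\sqrt2\,\eps^{1/4}q} \,\ge\, \frac{2}{q}.$$
Combining this with~\eqref{eq:X},~\eqref{eq:ZX} and Claim~\ref{cl:ET}, we obtain
$$\log Z(\lambda) \,\le\, (1+\sqrt\eps)(1+\eps)\varphi(\lambda)\sqrt n + 3\eps\mu.$$
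Since $\mu \le 2\varphi(\lambda)\sqrt n$ and $\eps$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sidon}]
The function $\log(1+u)/\sqrt u$ increases up to $u = 3.92\ldots$ and then decreases, and $(\log 4)/\sqrt3 < (\log 5)/2$. Hence $\varphi(\lambda) = \frac12\log(1+4\lambda)$ for $\lambda$ close to $1$. In particular, $\varphi(1) = \frac12\log 5$ and $\varphi'(1) = 2/5$. Now apply Theorem~\ref{thm:weightedS} and Lemma~\ref{lem:typical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
The lower bound is given by Proposition~\ref{prop:lower}. For the upper bound, set $\lambda = 4m^2/(\rho^2n)$, which lies in the range permitted in (S). By Theorem~\ref{thm:weightedS} and~\eqref{eq:phi}, the number of Sidon sets of size $m$ is at most
\[
\lambda^{-m}Z(\lambda) \,\le\, \bigg( \frac{\rho^2n}{4m^2} \bigg)^m e^{(2+o(1))m} \,=\, \bigg( \big( \kappa + o(1) \big)\frac{n}{m^2} \bigg)^m. \qedhere
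\]
\end{proof}

\section{Proof of Theorems~\ref{thm:C4} and~\ref{thm:Kst}}\label{sec:graphs}

Throughout this section we work in setting (G), and we write $c = (t-s+1)^{1/s}$ and $d = n^{1-1/s}$, so that $\mu = nd$ and $d^s = n^{s-1}$. Theorem~\ref{thm:Kst} is the case $\lambda = 1$ of the following result, in which $\eps_0$ is the constant from Theorem~\ref{thm:match}.

\begin{thm}\label{thm:weightedG}
If $|\lambda - 1| \le \eps_0$, then $Z(\lambda) \le (1+\lambda)^{(c/2+o(1))nd}$.
\end{thm}

We again begin with an outline. After passing to a suitable container $X$, we call two vertices \emph{twins} if they have $\Omega(d)$ common neighbours in $X$. Claims~\ref{cl:linked} and~\ref{cl:twins} show that each vertex has boundedly many twins, and that twins account for nearly all copies of $K_{s,t}$ in $X$. We then split each vertex into several copies, one for each connected class of twins in its neighbourhood. Claim~\ref{cl:Furedi}, which is a weighted form of F\"uredi's argument~\cite{Fur2}, bounds the degrees of the resulting graph $F$. Finally, Claim~\ref{cl:matching} shows that every $K_{s,t}$-free subgraph of $X$ is close to a matching of $F$.

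\begin{proof}[Proof of Theorem~\ref{thm:weightedG}]
Fix $\eps > 0$, and let $X_0$ be the graph given by Lemma~\ref{lem:first}; it has at most $Knd$ edges. By~\eqref{eq:small}, we can choose $\delta > 0$ so that
\begin{equation}\label{eq:delta}
\sum_{T \subset X_0,\; |T| \le 3\delta nd} \lambda^{|T|} \,\le\, e^{\eps nd}.
\end{equation}

We first remove the vertices of high degree. Let $W$ be the set of vertices of degree greater than $Ld$ in $X_0$, where $L$ is a large constant, so that $|W| \le 2Kn/L$. If $G$ is $K_{s,t}$-free, then counting stars with $s$ leaves gives $\sum_v (\deg_G(v) - s)_+^s \le tn^s$. By H\"older's inequality, the number of edges of $G$ that meet $W$ is at most
$$s|W| + |W|^{1-1/s}t^{1/s}n \,\le\, \delta nd,$$
provided $L$ is large enough. By~\eqref{eq:delta}, deleting all edges that meet $W$ therefore reduces $Z_{X_0}(\lambda)$ by a factor of at most $e^{\eps nd}$.

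Next, apply Lemma~\ref{lem:pairs}, with $q = 1$ and with $\eps/K$ in place of $\eps$, to the $st$-uniform hypergraph of copies of $K_{s,t}$ in the remaining graph. We obtain a graph $X \subset X_0$, of maximum degree at most $Ld$, such that
\begin{equation}\label{eq:XG}
Z(\lambda) \,\le\, e^{3\eps nd}Z_X(\lambda).
\end{equation}
We also obtain a graph $\Gamma$ on the edges of $X$, of maximum degree at most a constant $B$, such that every copy of $K_{s,t}$ in $X$ has two edges that are adjacent in $\Gamma$. From now on, $N(v)$ denotes the neighbourhood of $v$ in $X$.

For each $a \in N(v)$, let $J(v,a)$ consist of $v$ and the endpoints of all $\Gamma$-neighbours of the edge $va$. For a tuple $U = (v_1,\ldots,v_s) \in [n]^s$, define
$$N^*(U) \,=\, \big\{ a \in N(v_1) \cap \dots \cap N(v_s) \,:\, v_j \notin J(v_i,a) \text{ whenever } i \ne j \big\}.$$
Since $|J(v,a)| \le 2B+1$, for every vertex $a$ and every $Y \subset N(a)$ we have
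\begin{equation}\label{eq:generic}
\big| \big\{ U \in Y^s : a \notin N^*(U) \big\} \big| \,\le\, s^2(2B+1)|Y|^{s-1}.
\end{equation}
Say that distinct $a,b \in N^*(U)$ are \emph{linked} if $v_ia$ and $v_ib$ are adjacent in $\Gamma$ for some $i$.

\begin{cclaim}\label{cl:linked}
Any $t$ elements of $N^*(U)$ include a linked pair. Consequently, $|N^*(U)| \le C_1 := t(sB+1)$.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:linked}]
If $N^*(U)$ is non-empty, then the entries of $U$ are distinct. So $t$ elements of $N^*(U)$ form, with $U$, a copy of $K_{s,t}$, and this copy has edges $v_ia$ and $v_jb$ that are adjacent in $\Gamma$. Then $v_j \in J(v_i,a)$, so $i = j$, and $a$ and $b$ are linked. The second statement follows by a greedy choice, since each element is linked to at most $sB$ others.
\end{proof}

Choose $\gamma \in (0,1)$ such that $sBLC_1^{s-1}\gamma \le \eps^s$. Let $\T$ be the graph on $[n]$ in which distinct $a$ and $b$ are adjacent if $|N(a) \cap N(b)| \ge \gamma d$. Call $U$ \emph{bad} if $N^*(U)$ contains a linked pair that is not an edge of $\T$.

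\begin{cclaim}\label{cl:twins}
The graph $\T$ has maximum degree $O(1)$, and at most $sBL\gamma n^s$ tuples are bad.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:twins}]
Fix $a$. By Claim~\ref{cl:linked}, there are at most $C_1(Ld)^s$ pairs $(U,b)$ with $a,b \in N^*(U)$. By~\eqref{eq:generic}, each $\T$-neighbour $b$ of $a$ occurs in at least $(\gamma d)^s/2$ of these pairs. Thus $a$ has degree at most $2C_1(L/\gamma)^s$ in $\T$.

To specify a bad tuple, first choose $i$, the vertex $v_i$, and a pair $a,b$ that is linked through $v_i$ but is not an edge of $\T$. There are at most $s \cdot nLd \cdot B$ ways to do so. The other entries lie in $N(a) \cap N(b)$, so there are at most $(\gamma d)^{s-1}$ choices for them. As $nd^s = n^s$, the claim follows.
\end{proof}

Fix an integer $R \ge L/\delta$. For each vertex $v$, let $\PP_v$ be the collection of components of $\T[N(v)]$ that have at most $R$ vertices.

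\begin{cclaim}\label{cl:Furedi}
$\displaystyle \sum_{v \in [n]} \sum_{P \in \PP_v} |P|^{1-1/s} \,\le\, (c + 2\eps)nd$.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:Furedi}]
Set $w(v,a) = |P|^{-1/s}$ if $a \in P \in \PP_v$, and $w(v,a) = 0$ if there is no such $P$. For each vertex $v$, and each tuple of vertices $A$, define
$$\omega(v) = \sum_{a \in [n]} w(v,a) \qquad \text{and} \qquad x(A) = \sum_{v \in [n]} \prod_{a \in A} w(v,a).$$
We must bound $\sum_v \omega(v)$. Call a tuple \emph{scattered} if its entries are distinct and pairwise non-adjacent in $\T$. Fix a scattered tuple $A$ of length $s-2$ (when $s = 2$ it is empty, and $x(A) = n$). In the sums below, $b$ ranges over the vertices for which $(A,b)$ is scattered. We have
\begin{equation}\label{eq:expand}
x(A,b)^s \,=\, \sum_{U \in [n]^s} \, \prod_{i=1}^s \bigg( w(v_i,b) \prod_{a \in A} w(v_i,a) \bigg),
\end{equation}
and we shall divide the terms, each of which is at most $1$, into three groups.

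First, consider the tuples $U$ such that some entry of $(A,b)$ is not in $N^*(U)$. Every non-zero term in the definition of $x(A,b)$ is at least $1/R$, so at most $Rx(A,b)$ vertices contribute to it. Applying~\eqref{eq:generic} to this set of vertices, we see that these tuples contribute at most $C_2\,x(A,b)^{s-1}$ to~\eqref{eq:expand}, for some constant $C_2$.

Second, let $E(A)$ be the number of pairs $(U,b)$ such that $U$ is bad and every entry of $(A,b)$ is in $N^*(U)$. By Claims~\ref{cl:linked} and~\ref{cl:twins} and the choice of $\gamma$,
\begin{equation}\label{eq:E}
\sum_A E(A) \,\le\, C_1^{s-1} \cdot sBL\gamma n^s \,\le\, (\eps n)^s.
\end{equation}

Third, suppose that $U$ is not bad and that $N^*(U)$ contains $A$. Let $Y$ be the set of $b \in N^*(U)$ such that $(A,b)$ is scattered. Then $\T[Y]$ has at most $t-s+1$ components. Indeed, otherwise $A$ and representatives of $t-s+2$ components would give $t$ elements of $N^*(U)$ with no linked pair, contradicting Claim~\ref{cl:linked}. Each component $C$ of $\T[Y]$ lies inside a component of $\T[N(v_i)]$, so $w(v_i,b) \le |C|^{-1/s}$ for every $i$ and every $b \in C$. Hence
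$$\sum_{b \in Y} \prod_{i=1}^s w(v_i,b) \,\le\, t-s+1 \,=\, c^s.$$
Summed over $U$ and $b$, the terms in this group therefore contribute at most $c^sx(A)^s$.

Since $(y - C_2)_+^s \le (y^s - C_2y^{s-1})_+$ for $y \ge 0$, we have shown that
$$\sum_b \big( x(A,b) - C_2 \big)_+^s \,\le\, c^sx(A)^s + E(A).$$
By H\"older's inequality, $\sum_b x(A,b) \le C_2n + cd\,x(A) + d\,E(A)^{1/s}$. We now sum this over the at most $n^{s-2}$ choices of $A$. By~\eqref{eq:E} and H\"older's inequality we have $\sum_A E(A)^{1/s} \le \eps nd^{s-2}$. By Claim~\ref{cl:twins}, each set $N(v)$ contains only $O(d^{s-2})$ tuples of length $s-1$ that are not scattered. Since $n^{s-1} = o(nd^{s-1})$, we conclude that
$$\sum_v \omega(v)^{s-1} \,\le\, cd\sum_v \omega(v)^{s-2} + 2\eps nd^{s-1}.$$
Finally, $y^{s-2}(y - cd) \ge (cd)^{s-2}(y - cd)$ for all $y \ge 0$. As $c \ge 1$, it follows that $\sum_v (\omega(v) - cd) \le 2\eps nd$.
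\end{proof}

Define a graph $F$ whose vertices are the pairs $(v,P)$ with $P \in \PP_v$, by joining $(v,P)$ to $(a,P')$ if $a \in P$ and $v \in P'$. We identify this edge of $F$ with the edge $va$ of $X$; distinct edges of $F$ correspond to distinct edges of $X$. The degree of $(v,P)$ is at most $|P|$, and $1/2 \le 1 - 1/s$, so Theorem~\ref{thm:match} and Claim~\ref{cl:Furedi} give
\begin{equation}\label{eq:MF}
M_F(\lambda) \,\le\, (1+\lambda)^{(c/2+\eps)nd}.
\end{equation}

\begin{cclaim}\label{cl:matching}
Every $K_{s,t}$-free graph $G \subset X$ can be made into a matching of $F$ by deleting at most $3\delta nd$ edges.
\end{cclaim}

\begin{proof}[Proof of Claim~\ref{cl:matching}]
Call $v$ \emph{heavy} if $\deg_G(v) \ge \delta d$. First delete the at most $\delta nd$ edges that have an endpoint which is not heavy.

Given distinct vertices $a$ and $b$, the $G$-neighbourhood of each of their heavy common neighbours contains $\Omega(d^{s-2})$ sets of size $s$ that include $a$ and $b$. Each such set has fewer than $t$ common neighbours in $G$. Thus $a$ and $b$ have $O((n/d)^{s-2}) = o(d)$ heavy common neighbours in $G$. By Claim~\ref{cl:twins}, only $O(n)$ pairs $a,b$ are within distance $2R$ in $\T$. Hence, by deleting $o(nd)$ further edges, we can ensure that any two remaining neighbours of any vertex are at distance greater than $2R$ in $\T$.

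Now fix $v$, and consider its remaining neighbours that lie in components of $\T[N(v)]$ with more than $R$ vertices. The balls of radius $R$ around them in $\T[N(v)]$ are disjoint, and each has more than $R$ vertices. There are therefore at most $Ld/R \le \delta d$ such neighbours. Delete the edges from $v$ to these neighbours, for every $v$.

All edges that remain are edges of $F$. No two of them meet at a vertex $(v,P)$, since any two elements of $P$ are within distance $R$ in $\T$.
\end{proof}

By Claim~\ref{cl:matching} and~\eqref{eq:delta}, we have $Z_X(\lambda) \le e^{\eps nd}M_F(\lambda)$. Together with~\eqref{eq:XG} and~\eqref{eq:MF}, this gives
$$Z(\lambda) \,\le\, e^{4\eps nd}(1+\lambda)^{(c/2+\eps)nd}.$$
Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C4}]
In each case $H = K_{s,t}$ satisfies $\ex(n,H) = (c/2+o(1))nd$. This is due to Brown~\cite{Brown} and Erd\H{o}s, R\'enyi and S\'os~\cite{ERS} for $C_4 = K_{2,2}$, to F\"uredi~\cite{Fur1} for $K_{2,t}$, and to Brown~\cite{Brown} and F\"uredi~\cite{Fur2} for $K_{3,3}$. The subgraphs of an extremal graph show that $Z(\lambda) \ge (1+\lambda)^{\ex(n,H)}$. Hence, by Theorem~\ref{thm:weightedG},
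$$\frac{\log Z(\lambda)}{\ex(n,H)} \,\to\, \log(1+\lambda)$$
whenever $|\lambda - 1| \le \eps_0$. The case $\lambda = 1$ gives the number of $H$-free graphs, and Lemma~\ref{lem:typical} gives their typical number of edges.
\end{proof}

Finally, we observe that some restriction on $\lambda$ in Theorem~\ref{thm:weightedG} is necessary. Following the construction in~\cite{MS}, take an extremal $C_4$-free graph on $\lfloor n/2 \rfloor$ vertices, double each vertex, and replace each edge by an arbitrary matching between the corresponding pairs. All of the resulting graphs are $C_4$-free, and so
$$\log Z(\lambda) \,\ge\, \big( 2^{-3/2}\log(1+4\lambda+2\lambda^2) + o(1) \big)\,\ex(n,C_4).$$
At $\lambda = 0.9$ this exceeds $\log(1+\lambda)\,\ex(n,C_4)$ by a positive proportion. At $\lambda = 1$ it falls short by less than one per cent.

\end{document}
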